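# Non-vanishing of Dirichlet theta functions at the central point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Louboutin's conjecture that θ(1,χ) ≠ 0 for every Dirichlet character χ of prime conductor. We also prove that, over all conductors, θ(1,χ) vanishes for only finitely many primitive characters.

## 1. Introduction

Let χ be a primitive Dirichlet character of conductor $N\ge3$, with $\chi(-1)=(-1)^\kappa$ and $\kappa\in\{0,1\}$. Put
$$\theta(1,\chi)=\sum_{n\ge1}\chi(n)\,n^\kappa e^{-\pi n^2/N}.$$
When this value is non-zero, the root number of $L(s,\chi)$ equals $\theta(1,\chi)/\overline{\theta(1,\chi)}$. Louboutin conjectured that it is non-zero whenever $N$ is prime (see [LM, BMT, Ha1]). To my knowledge, the best previous results are the following.

- Louboutin [Lo] and Louboutin–Munsch [LM] proved non-vanishing for $\gg p/\log p$ odd and even characters modulo $p$, respectively. De la Bretèche, Munsch and Tenenbaum [BMT] obtained $p/(\log p)^{0.086\ldots+o(1)}$ even characters.
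- Harper [Ha2] announced a positive proportion in July 2026.
- Bengoechea [Be] treated the non-quadratic characters modulo large primes $p$ for which $(p-1)/2$ is prime.
- Cohen and Zagier [CZ] found that for $N\le52100$ the value vanishes for exactly two conjugate pairs of characters, of conductors 300 and 600.

**Theorem A.** *If χ is primitive of prime conductor, then $\theta(1,\chi)\ne0$.*

**Theorem B.** *There is an effectively computable $N_*$ such that $\theta(1,\chi)\neq0$ for every primitive χ of conductor $N>N_*$.*

Our $N_*$ is far larger than 52100, so we do not prove that the examples of Cohen and Zagier are the only ones.

**Method.** We study theta values at CM points, as in Hopkins's work on split-CM points [Ho], which builds on Pacetti [Pa]. There, theta values of growing level at CM points live on a fixed finite list of CM abelian varieties. Their dependence on the level is then governed by finite data about embeddings of a quadratic order.

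Our setting is analogous, with the variety $\mathbb C/\mathbb Z[i]$. The finite datum is the position of $\mathbb Z[i]$ in $M_2(\mathbb Z/N)$ relative to the diagonal matrices. For Theorem A we pass to a Heegner point if $p$ splits in $\mathbb Z[i]$, and we use supersingular reduction if it does not. For Theorem B we show that one vanishing value forces a discrete Gaussian to be orthogonal to an impossibly large subspace.

Complex multiplication was first applied to these values in [CZ, Be]. Combining Galois conjugation with an average is an idea of Rohrlich [Ro]. Tori acting in the Weil representation appear in a similar role in [Ya, KR].

We write $e(x)=e^{2\pi ix}$. Implied constants are effective, and depend at most on ε unless otherwise stated.

## 2. The Weil representation and Galois conjugation

Let $V$ be the space of functions on $\mathbb Z/N$, with $\langle f,g\rangle=\sum f\bar g$. Put
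$$\theta_f(\tau)=\sum_{n\in\mathbb Z}f(n)n^\kappa e\Big(\frac{n^2\tau}{2N}\Big),\qquad \vartheta(\tau)=\sum_{n\in\mathbb Z}e\Big(\frac{n^2\tau}2\Big),\qquad \Phi_f=\frac{\theta_f}{\vartheta^{1+2\kappa}}.$$
Thus $\theta_\chi(i)=2\theta(1,\chi)$. Identify a column vector $\mu=(a,b)$ with $a+bi$, and define unitary operators
$$\mathcal Ff(x)=\frac1{\sqrt N}\sum_yf(y)e\Big(\frac{xy}N\Big),\quad \mathcal Mf(x)=e\Big(\frac{x^2}N\Big)f(x),\quad H(\mu)f(x)=e\Big(\frac{a(2x+b)}{2N}\Big)f(x+b).$$
Let $J=\mathcal F^2$, so that $Jf(x)=f(-x)$. Superscripts ± denote even and odd parts.

Up to sign, $H(\mu)$ depends only on μ mod $N$, and these $N^2$ operators form an orthogonal basis of $\operatorname{End}V$. For $d\mid N$, an operator has *level $d$* if it is a linear combination of the $H(\mu)$ with $d\mu\equiv0\pmod N$.

Let $\Gamma_\theta$ be generated by $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$. It consists of the matrices in $SL_2(\mathbb Z)$ congruent to $1$ or $S$ modulo 2. Write $\gamma\in\Gamma_\theta$ as a word in these generators, and let $\rho(\gamma)$ be the same word in $\mathcal F$ and $\mathcal M^{-1}$. Checking on generators gives
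$$\rho(\gamma)H(\mu)\rho(\gamma)^{-1}=H(\gamma\mu),\qquad \Phi_f\circ\gamma=c_\gamma\Phi_{\rho(\gamma)^{-1}f},\tag{1}$$
where $c_\gamma$ is a root of unity. For $\gamma=S$ the second formula is Poisson summation, with $c_S=i^\kappa$.

The first formula determines $\rho(\gamma)$ up to a scalar. It shows that $\rho(\gamma)$ is proportional to $f(x)\mapsto f(ax)$ when $\gamma\equiv\operatorname{diag}(a,a^{-1})\pmod{2N}$.

Throughout, $q=p^k$ denotes a prime power exactly dividing $N$. We have $V=\bigotimes V_q$ and $\chi=\bigotimes\chi_q$. Define $\mathcal F_q,\mathcal M_q,H_q,\rho_q$ and levels on $V_q$ in the same way. For this, replace $e(x/N)$ by $e_q(x)=e(\{x/N\}_p)$, where $\{\cdot\}_p$ is the $p$-adic fractional part. Then $\rho=\bigotimes\rho_q$, and up to scalars $\rho_q(\gamma)$ depends only on γ mod $q$ (mod $2q$ if $p=2$).

Hence ρ extends to a projective representation of the closure of $\Gamma_\theta$ in $SL_2(\hat{\mathbb Z})$. This closure contains
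$$T=\prod_pT_p,\qquad T_p=\Big\{\begin{pmatrix}a&-b\\b&a\end{pmatrix}\in SL_2(\mathbb Z_p)\Big\}.$$
We identify the displayed matrix with multiplication by $a+bi$. For $t\in T_p$, the operators $\rho_q(t)$ and $\mathcal F_q$ commute up to a scalar. That scalar is 1, since $\operatorname{tr}\mathcal F_q$ is a non-zero Gauss sum (note that $q\ne2$). For $f\in V_q$ put
$$W(f)=\operatorname{span}\{\rho_q(t)f:t\in T_p\}.$$

**Lemma 1.** *Suppose $\theta_\chi(i)=0$. For every square $s\in\hat{\mathbb Z}^\times$ and every $f\in\bigotimes_qW(\chi_q^s)$, we have $\theta_f(i)=0$.*

*Proof.* We use Shimura reciprocity in the following form [GS; Be, §3]. The group $GL_2(\mathbb Z/M)$ acts on the right on modular functions of level $M$ with coefficients in $\mathbb Q(e(1/M))$. Here $SL_2$ acts by composition, and $\operatorname{diag}(1,d)$ acts on coefficients by $e(1/M)\mapsto e(d/M)$. If $h$ is finite at $i$ and $g\in(\mathbb Z[i]/M)^\times$, then $h^g(i)$ is a Galois conjugate of $h(i)$.

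Take $h=\Phi_\chi$, with $M$ sufficiently divisible. For $s=a^2$ and $t\in T$, take
$$g=at^{-1}=\operatorname{diag}(1,s)\operatorname{diag}(a,a^{-1})\,t^{-1}.$$
Dilations preserve the line through $\chi^s$. So by (1), $h^g$ is a non-zero multiple of $\Phi_{\rho(t)\chi^s}$, which therefore vanishes at $i$. The vectors $\rho(t)\chi^s$ span the stated tensor product. ∎

## 3. The orbit of a character modulo a prime

Let $q=p\ge5$. Fix a valuation ring $\mathcal O\subset\overline{\mathbb Q}$ above $p$, with maximal ideal $\mathfrak p$. Let ω be the Teichmüller character, so that $\omega(x)\equiv x\pmod{p\mathcal O}$, and let φ be the Legendre symbol. Let $A$ be the diagonal subgroup of $G=SL_2(\mathbb F_p)$, and let $\bar T\subset G$ be the image of $T_p$.

After rescaling, $\rho_p$ is a true representation of $G$, the Weil representation [Ge]. In it, $\operatorname{diag}(a,a^{-1})$ acts by $f(x)\mapsto\phi(a)f(ax)$. Write $\dim V_p^\pm=n+1$, so that $n=(p-1)/2$ or $(p-3)/2$ respectively.

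**Lemma 2.** *Let $\chi\in V_p^\pm$ be a non-trivial character.*

1. *If $\chi\ne\phi$, then $W(\chi)$ has codimension $O(p^{2/3})$ in $V_p^\pm$. If $\chi=\phi$, then $\dim W(\chi)\ge n/2$.*
2. *If $p\equiv1\pmod 4$, χ is odd, and $g\in G$ satisfies $g\bar Tg^{-1}=A$, then $\rho_p(g)W(\chi)$ contains ω and $\omega^3$.*

*Proof.* Reduce a $G$-stable $\mathcal O$-lattice in $V_p^\pm$ modulo $\mathfrak p$. We first recall why the reduction is $\operatorname{Sym}^n$.

For the action of $A$, the vector $\omega^l$ has weight $l+(p-1)/2$ modulo $p-1$, and the delta function at 0 has weight $(p-1)/2$. So the weights are the classes with the parity of $n$, and only $(p-1)/2$ can be repeated. The irreducible $\overline{\mathbb F}_p[G]$-modules are the $\operatorname{Sym}^m$ with $0\le m<p$. Every composition factor therefore contains the weight 0 if $n$ is even, and the weight 1 if $n$ is odd. Hence there is only one factor.

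A suitable multiple of χ reduces to a non-zero vector whose weight is not $(p-1)/2$. This vector is a multiple of a monomial $X^aY^b$ with $a+b=n$. Moreover $a=b$ exactly when $\chi=\phi$.

The linear forms $Z_\pm=X\pm\sqrt{-1}\,Y$ have eigenvalues $t^{\pm1}$ under $\bar T\subset\overline{\mathbb F}_p^\times$. Our monomial is proportional to
$$\sum_mc_mZ_+^{n-m}Z_-^m,\qquad\text{where}\quad \sum_mc_mx^m=(1+x)^a(1-x)^b\in\mathbb F_p[x].$$
Since $p\nmid|\bar T|$, isotypic projections commute with reduction. So if $c_m\ne0$, the lift of the character $t^{n-2m}$ occurs in $W(\chi)$. These characters are distinct for $0\le m<n$.

If $a=b$, all $c_m$ with even $m\le n$ are non-zero, as required. Otherwise put $\delta=a-b\ne0$ and $d_m=m!\,c_m$. The differential equation of $(1+x)^a(1-x)^b$ gives
$$d_{m+1}=\delta d_m+m(m-n-1)d_{m-1}.$$
Since $d_0=1$, there are no two consecutive zeros in $[0,n]$. If $d_m=0$, then $d_{m+h}=D_h(m)d_{m+1}$, where
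$$D_0=0,\quad D_1=1,\quad D_{h+1}(x)=\delta D_h(x)+(x+h)(x+h-n-1)D_{h-1}(x).$$
By induction, the leading terms of $D_{2r+1}$ and $D_{2r}$ are $x^{2r}$ and $r\delta x^{2r-2}$. So for $0<h<p$, a gap of length $h$ between zeros occurs at most $h$ times. The number of zeros is therefore $O(L^2+p/L)$ for every $1\le L<p$. Taking $L=p^{1/3}$ proves (1).

In (2), $n$ is odd, so $c_0,c_1,c_{n-1},c_n$ are all non-zero. Thus $\rho_p(g)W(\chi)$ contains the $A$-eigenlines of weights $\pm n$ and $\pm(n-2)$. The vectors ω and $\omega^3$ have weights $-n$ and $2-n$. ∎

## 4. Proof of Theorem A

For $N=3$, the non-zero terms of the series alternate in sign and decrease in size. So let $N=p\ge5$, and keep the notation of §3. Write $\chi=\omega^j$ with $1\le j\le p-2$. Put $\zeta=e(1/p)$ and $\varpi=\zeta-1$, so that $\varpi^{p-1}\mathcal O=p\mathcal O$. Let $B\subset G$ be the upper triangular subgroup.

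### 4.1. Two preliminaries

**Lemma 3.** *For $g\in G$, some multiple $u_g$ of $\rho(g)\chi$ takes values in $\mathcal O$ and satisfies, modulo $\mathfrak p$,*
$$u_g(x)\equiv\begin{cases}x^j&\text{if }g\in B,\\ x^{p-1-j}&\text{if }g\in BS,\\ x^\kappa&\text{otherwise.}\end{cases}$$

*Proof.* Up to scalars, $B$ acts by operators $f(x)\mapsto\zeta^{bx^2}f(ax)$. These preserve monomials modulo $\mathfrak p$, up to units. Also $\mathcal F\chi$ is a multiple of $\bar\chi$. By the Bruhat decomposition, it remains to consider, for $0<b<p$ and $0\le x<p$,
$$\sum_{y=1}^{p-1}\chi(y)\zeta^{by^2+xy}=\sum_{r\ge0}\varpi^r\sum_{y=1}^{p-1}\chi(y)\binom{by^2+xy}r.$$
Modulo $p\mathcal O$, the sum $\sum_y\chi(y)y^m$ is $-1$ if $p-1\mid j+m$, and is 0 otherwise. Hence, with $r=(p-1-j+\kappa)/2$, the displayed expression is congruent to $-\varpi^rb^{r-\kappa}(rx)^\kappa/r!$ modulo $\varpi^{r+1}$. ∎

Now let $X=\vartheta^4=1+\cdots$ and $Y=\vartheta_2(0,\tau)^4=16e(\tau/2)+\cdots$. Every modular form $F$ of even weight $w$ on Γ(2) is a homogeneous polynomial in $X,Y$, and $Y(i)=X(i)/2$. Define
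$$\operatorname{ev}F=F(i)/X(i)^{w/2}.$$
The Fourier expansions of the $X^{w/2-r}Y^r$ form a triangular system with unit diagonal. Consequently:

> (∗) If $F$ has Fourier coefficients in $\mathcal O$, then $\operatorname{ev}F\in\mathcal O$. The same holds with $\mathfrak p$ in place of $\mathcal O$.

From $E_4=X^2-XY+Y^2$ and $\Delta=2^{-8}X^2Y^2(X-Y)^2$ we get $\operatorname{ev}E_4=3/4$ and $\operatorname{ev}\Delta=2^{-12}$. Both are units.

### 4.2. The case $p\equiv3\pmod4$

Up to a unit, $u_g$ depends only on $gA$. Put
$$\mathcal N=\prod_{g\in G/A}\theta_{u_g}.$$
This has even weight $w=p(p+1)(1+2\kappa)/2$. By (1), $\Gamma_\theta$ acts on $\prod\Phi_{u_g}$ by scalars. The scalars for the two generators have orders dividing 2 and $p$. So $\mathcal N^{2p}$ is a modular form of weight $2pw$ on Γ(2).

The three cases of Lemma 3 account for $p$, $p$ and $p(p-1)$ cosets. Let $D=(2\pi i)^{-1}d/d\tau$. We have
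$$\Big(\sum_nn^{2m}e(n^2\tau/2p)\Big)^p\equiv(2D)^m\vartheta\pmod p.$$
Therefore, up to a unit,
$$\mathcal N\equiv(D^\kappa\vartheta)^{p-1}\,D^m\vartheta\;D^{m'}\vartheta\pmod{\mathfrak p},\qquad m=\frac{j+\kappa}2,\quad m'=\frac{p-1-j+\kappa}2.$$
Both $m$ and $m'$ are at most $(p-1)/2$. Recall the classical formulas
$$\frac{D\vartheta}\vartheta=\frac{E_2+2Y-X}{24},\qquad \frac{DY}Y=\frac{E_2+2X-Y}6,\qquad DE_2=\frac{E_2^2-E_4}{12}.$$
They give $D^r\vartheta=\vartheta R_r(E_2,X,Y)$, where $R_r$ is homogeneous of degree $r$ over $\mathbb Z[1/6]$. The coefficient of $E_2^r$ is $24^{-r}\cdot1\cdot3\cdots(2r-1)$, which is a unit for $r\le(p-1)/2$.

Put $\tilde R_r=R_r(E_{p+1},E_{p-1}X,E_{p-1}Y)$, a modular form of weight $r(p+1)$. Since $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2\pmod p$, we get, up to a unit,
$$\mathcal N\equiv X^{(p+1)/4}\,\tilde R_\kappa^{\,p-1}\tilde R_m\tilde R_{m'}\pmod{\mathfrak p}.\tag2$$
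The right side has weight $(p+1)\big(\tfrac12+\kappa(p-1)+m+m'\big)$, which is exactly $w$.

As $p-1\equiv2\pmod4$, the form $E_6$ divides $E_{p-1}$, and so $E_{p-1}(i)=0$. The reductions of $E_{p-1}$ and $E_{p+1}$, as polynomials in $E_4$ and $E_6$, are coprime over $\mathbb F_p$ [Sw, Theorem 2]. Hence $\operatorname{ev}E_{p+1}$ is a unit, and so is $\operatorname{ev}\tilde R_r$ for $r\le(p-1)/2$.

By (2) and (∗), $\operatorname{ev}\mathcal N^{2p}$ is a unit. Since $\theta_\chi$ is a factor of $\mathcal N$, we conclude that $\theta_\chi(i)\ne0$.

### 4.3. The case $p\equiv1\pmod4$

Choose $\gamma\in\Gamma_\theta$ such that $\gamma S\gamma^{-1}$ is diagonal modulo $p$. Then $\gamma\bar T\gamma^{-1}=A$. Also $\gamma\notin B\cup BS$ modulo $p$, because $S\notin B$.

Put $\tau_1=\gamma i$ and $\tau_0=\tau_1/p$. The lattice $\Lambda=\mathbb Z\tau_1+\mathbb Z$ and its sublattices $\mathbb Zp\tau_1+\mathbb Z$ and $\mathbb Z\tau_1+p\mathbb Z$ are $\mathbb Z[i]$-modules. The two sublattices are therefore $\alpha\Lambda$ and $\bar\alpha\Lambda$, where $p=\alpha\bar\alpha$. It follows that
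$$\Delta(\tau_0)/\Delta(\tau_1)=\Delta(\tau_1)/\Delta(p\tau_1)=\alpha^{12}.$$

Choose $\mathcal O$ so that α is a unit. Both $\tau_0$ and $\tau_1$ are $SL_2(\mathbb Z)$-equivalent to $i$, so $Y/X\in\{\frac12,-1,2\}$ at these points. Hence
$$\eta(\tau_0),\ \eta(\tau_1),\ \vartheta(\tau_0),\ \vartheta(\tau_1)\ \text{ agree up to units of }\mathcal O.\tag3$$

We claim that, for either value of κ,
$$\Phi_f(\tau_1)\in\mathcal O\quad\text{for every }f:\mathbb F_p\to\mathcal O.\tag4$$

Let $h=\Phi_f^{24}\Delta(\tau)/\Delta(p\tau)$ and $\gamma'\in\Gamma_\theta$. If $\gamma'\in B$ modulo $p$, then $\rho(\gamma')^{-1}=cM_1$. Otherwise $\rho(\gamma')^{-1}=cM_1\mathcal FM_2$. Here the $M_r$ are monomial matrices whose non-zero entries are roots of unity. Taking determinants shows that $c$ is a root of unity.

In the first case, $\Phi_f\circ\gamma'$ has coefficients in $\mathcal O$, and $\gamma'$ fixes the Δ-quotient. In the second case, $\Phi_f^{24}\circ\gamma'$ has coefficients in $p^{-12}\mathcal O$, and the quotient becomes $p^{12}\Delta(\tau)/\Delta((\tau+b)/p)$ for some integer $b$.

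So each of the finitely many translates $h\circ\gamma'$ has coefficients in $\mathcal O$. Apply (∗) to their elementary symmetric functions, multiplied by a large power of Δ. This shows that $h(\gamma i)$ is integral over $\mathcal O$. Since α is a unit, (4) follows.

**Even χ.** By Lemma 3, $u_\gamma\equiv1$. By (4),
$$\Phi_{u_\gamma}(\tau_1)\equiv\vartheta(\tau_0)/\vartheta(\tau_1)\pmod{\mathfrak p}.$$
The right side is a unit by (3). So $\theta_\chi(i)\ne0$ by (1).

**Odd χ.** Suppose $\theta_\chi(i)=0$. Lemmas 1 and 2(2), together with (1), give $\Phi_\omega(\tau_1)=\Phi_{\omega^3}(\tau_1)=0$.

The function $f_a(x)=\zeta^{ax}-\zeta^{-ax}$ is a combination of the $\omega^l$ with $l$ odd and $1\le l\le p-2$. The binomial expansion used in Lemma 3 shows that the coefficient of $\omega^l$ lies in $\varpi^l\mathcal O$. Hence $\Phi_{f_a}(\tau_1)\in\varpi^5\mathcal O$, by (4).

Let $\vartheta_r(z)=\vartheta_r(z,\tau_0)$ be the Jacobi theta functions, normalised by $\vartheta_3(z)=\sum e(n^2\tau_0/2+nz)$. Using (3), and (4) with $\kappa=0$, we have for all integers $a$
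$$\frac{\vartheta_3'(a/p)}{\pi\vartheta_3(0)^3}\in\varpi^5\mathcal O,\qquad \frac{\vartheta_3(a/p)}{\vartheta_3(0)}\in\mathcal O.\tag5$$

We use three classical identities [WW, Ch. 21]:
$$\vartheta_3(2z)\vartheta_3(0)^3=\vartheta_3(z)^4+\vartheta_1(z)^4,\qquad \Big(\frac{\vartheta_1}{\vartheta_3}\Big)'=\pi\vartheta_3(0)^2\frac{\vartheta_2\vartheta_4}{\vartheta_3^2},$$
$$(\vartheta_1\vartheta_2\vartheta_3\vartheta_4)(z)=\eta(\tau_0)^3\vartheta_1(2z).$$
Divide the first by $\vartheta_3(z)^4$, differentiate, and apply the other two. This gives
$$\vartheta_3(0)\vartheta_3(z)\big[\vartheta_3'(2z)\vartheta_3(z)-2\vartheta_3(2z)\vartheta_3'(z)\big]=2\pi\eta(\tau_0)^3\vartheta_1(z)^2\vartheta_1(2z).$$

Divide by $\pi\vartheta_3(0)^6$ and take the product over $z=a/p$ with $0<a<p$. By (5), the left side lies in $p^5\mathcal O$. The triple product formula gives
$$\prod_{a=1}^{p-1}\vartheta_1(a/p)=p\,\eta(\tau_1)^2\eta(\tau_0)^{p-3}.$$
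So by (3), the right side is $p^3$ times a unit. This contradiction proves Theorem A. ∎

## 5. Higher prime powers

Let $q=p^k$ with $k\ge2$, and with $k\ge3$ if $p=2$. In this section χ is primitive modulo $q$, the sign ± is its parity, and $v$ is the $p$-adic valuation.

Factor $\chi=\xi\psi$, where ξ is trivial on $1+2p\mathbb Z_p$ and ψ is trivial on the roots of unity in $\mathbb Z_p$. There is a unit $c$, depending only on ψ, such that
$$\chi(y)=e_q(-c\log y)\qquad(y\in1+2p\mathbb Z_p).$$

Let $j\ge1$ with $2j+v(2)\le k$. For $z=y+ix\in\mathbb Z[i]/p^j$, define the *cell $V[z]$ of depth $j$*. It consists of the functions supported on $x+p^j\mathbb Z_p$ whose transform under $\mathcal F_q$ is supported on $y+p^j\mathbb Z_p$.

The cells have dimension $q/p^{2j}$. They are the joint eigenspaces of the operators $H_q(a,b)$ with $a,b\in p^{k-j}\mathbb Z_p$, and the eigenvalues are $e_q(ax-by)$. It follows that:

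- $\rho_q(g)V[z]=V[gz]$, by (1);
- the operators of level $p^j$ are exactly the combinations of projections onto cells of depth $j$;
- for a unit $x$, the restriction of χ to $x+p^j\mathbb Z_p$ lies in $V[c/x+ix]$.

We write $V[\Omega]=\bigoplus_{z\in\Omega}V[z]$.

**Lemma 4.** *Let $h\ge0$, $j\ge h+1+v(4)$ and $2(j+h)+v(2)\le k$. Let $I\subset\mathbb Z_p^\times$ be a union of classes modulo $p^j$ such that*
$$v\big((x+x')(x^2x'^2-c^2)\big)\le h\qquad\text{for all }x,x'\in I.$$
*Then $W(\chi1_I)$ is a sum of cells of depth $j+h$.*

*Proof.* Put $u=\chi1_I$. The space $W(u)$ is the range of the operator
$$Rf=\int_{T_p}\langle f,\rho_q(t)u\rangle\,\rho_q(t)u\,dt.$$
It suffices to show that $R$ has level $p^{j+h}$. That is, we must show that $\operatorname{tr}(H_q(\mu)R)=0$ whenever the smaller valuation $m$ of the two coordinates of μ satisfies $m<k-j-h$.

Writing $(a,b)=t\mu$ and $x'=x+b$, we have
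$$\operatorname{tr}(H_q(\mu)R)=q\int_{T_p}\int_{\mathbb Z_p}1_I(x)1_I(x')\,\chi(x'/x)\,e_q\big(a(x+b/2)\big)\,dx\,dt.$$
Put $r=k-m-h-1\ge j$. Substitute $x\mapsto x+y$ and $t\mapsto\exp(is)t$, with $y,s\in p^r\mathbb Z_p$. This preserves the measure and the indicator functions. By Taylor expansion, it multiplies the integrand by $e_q(L_1y+L_2s)$, where
$$L_1=a+\beta b,\qquad L_2=\frac{a^2}2-b\Big(x+\frac b2\Big)-\frac{ca}{x'},\qquad \beta=\frac c{xx'}.$$
Indeed, the higher terms have valuation at least $m+2r-v(4)\ge k$.

We have $aL_1-2L_2=(x+x')(b+\beta a)$. If both $L_1$ and $L_2$ had valuation greater than $m+h$, then so would $(x+x')(1-\beta^2)a$ and $(x+x')(1-\beta^2)b$. This contradicts the hypothesis. So $e_q(L_1y+L_2s)$ is a non-trivial character of $(p^r\mathbb Z_p)^2$. Averaging over $y,s$ shows that the integral is zero. ∎

**Lemma 5.** *Let $k\ge27$, and let $\Sigma_p=\{1+mp^{k-8}:0\le m<p^8\}$, a set of squares in $\mathbb Z_p^\times$. There is a $T_p$-orbit $\Omega\subset\mathbb Z[i]/p^{13}$ of elements not divisible by $p$, depending only on ψ, such that*
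$$\sum_{s\in\Sigma_p}W(\xi\psi^s)\supset V[\Omega]^\pm.$$

*Proof.* Since $(1+2p)^{4(p-1)}\not\equiv1\pmod{p^5}$, we can choose $x_0\in\{1,1+2p\}$ with $x_0^{4(p-1)}\not\equiv c^{2(p-1)}\pmod{p^5}$. Let $I$ be the union of the classes $\zeta x_0+p^8\mathbb Z_p$, where ζ runs over representatives of the roots of unity in $\mathbb Z_p$ modulo ±1.

For $x,x'\in I$ we have $v(x+x')\le1$ and $v(x^2x'^2-c^2)\le4$. Put $u=\chi1_I$. Lemma 4, with $h=5$ and $j=8$, gives $W(u)\supset V[\Omega]$, where Ω is the orbit of $c/x_0+ix_0$.

The characters $\psi^{s-1}$ with $s\in\Sigma_p$ are all the characters modulo $p^8$ that are trivial on roots of unity. So the span of the $\xi\psi^s$ contains $\chi1_{I\cup-I}=(1\pm J)u$. Finally, $W((1\pm J)u)=W(u)^\pm$. ∎

**Lemma 6.** *Let $p$ exceed a suitable absolute constant, and put $\Omega=(\mathbb Z[i]/p)^\times$. There is a set $\Sigma_p$ of $O(\log p)$ squares in $\mathbb Z_p^\times$, depending only on ψ, such that $\sum_{s\in\Sigma_p}W(\xi\psi^s)$ contains a subspace of codimension $O(q^{8/9}\log p)$ in $V[\Omega]^\pm$.*

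*Proof.* Let $j=\lfloor k/2\rfloor$ and $C_\ell=\{z\in\mathbb Z[i]/p^j:z\bar z=\ell\}$. For $b=p^{k-j}$ we have
$$\exp(ib)\equiv\begin{pmatrix}1&-b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}\pmod q.$$
Up to constants, the two factors act on $V[y+ix]$ by $e_q(bx^2/2)$ and $e_q(by^2/2)$. So the spaces $V[C_\ell]$ are the eigenspaces of $\rho_q(\exp(ib))$. In particular, the component $\chi^{(\ell)}$ of χ in $V[C_\ell]$ lies in $W(\chi)$.

Let $\mathcal L_c$ be the set of $\ell\in\mathbb F_p^\times$ for which $\ell+2c$ and $\ell-2c$ are both non-zero squares. Suppose that ℓ reduces into $\mathcal L_c$. The equations $x^2+y^2=\ell$ and $xy=c$ then have exactly four solutions modulo $p^j$. We write them as $\pm z,\pm z'$, with $z=y+ix$ and $z'=x+iy$. They satisfy $x^2\not\equiv y^2\pmod p$. Thus
$$\chi^{(\ell)}=(1\pm J)(u+u'),\qquad u=\chi1_{x+p^j\mathbb Z_p}\in V[z],\quad u'\in V[z'].$$

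The cyclic group $C_1$ acts simply transitively on $C_\ell$. So Lemma 4 with $h=0$ gives $W(u)=V[C_\ell]$. The image of $T_p$ modulo $q$ is also cyclic. Hence $V[C_\ell]$ is a sum of eigenlines $\mathbb Cw$ with distinct eigenvalues, and $\langle u,w\rangle\ne0$ for each of them. An eigenline in $V[C_\ell]^\pm$ lies in $W(\chi)$ whenever $\langle u+u',w\rangle\ne0$.

For a character λ of $C_1/\{\pm1\}$, let $M_\lambda$ act on $V[tz]$ by the scalar $\lambda(t)$. These operators permute the eigenlines of $V[C_\ell]^\pm$ freely. With $t_\ell=z'/z$ we have
$$\langle u+u',M_\lambda w\rangle=\langle u,w\rangle+\bar\lambda(t_\ell)\langle u',w\rangle.$$
This vanishes for at most one value of $\lambda(t_\ell)$. So $W(\chi)$ misses at most a proportion $1/o_\ell$ of these eigenlines, where $o_\ell$ is the order of $t_\ell$ in $C_1/\{\pm1\}$.

Since $t_\ell+\bar t_\ell=4c/\ell$, the class of $t_\ell$ determines ℓ up to sign. A cyclic group has at most $L^2$ elements of order at most $L$. So $o_\ell>p^{j/3}$ for all but $O(p^{2j/3})$ values of ℓ. Also $\dim V[C_\ell]\le2q/p^j$. Summing over all ℓ that reduce into $\mathcal L_c$, the number of missed eigenlines is $O(qp^{-j/3})=O(q^{8/9})$.

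Replacing ψ by $\psi^s$, with $s$ a square, replaces $\mathcal L_c$ by $s\mathcal L_c$. By Hasse's bound, $\mathcal L_c$ contains $p/8+O(\sqrt p)$ elements of each square class. So a given $\ell\in\mathbb F_p^\times$ lies in $s\mathcal L_c$ for at least a fifth of the squares $s$. Choosing $O(\log p)$ squares at random therefore covers $\mathbb F_p^\times$ with positive probability. ∎

## 6. Two estimates for the discrete Gaussian

Let $N$ be large. Let $\Theta\in V$ be the unit vector positively proportional to
$$x\mapsto\sum_{n\equiv x\ (N)}n^\kappa e^{-\pi n^2/N}.$$
Then $\theta_f(i)=0$ if and only if $f\perp\Theta$. By (1), $\mathcal F\Theta=i^\kappa\Theta$.

For $h(x)=x^\kappa e^{-\pi x^2}$ and $r=\alpha^2+\beta^2$, we have
$$\Big|\int_{\mathbb R}h(x+\beta)h(x)e(\alpha x)\,dx\Big|=\|h\|_2^2\,|1-\pi r|^\kappa e^{-\pi r/2}.$$
Apply Poisson summation, using the case $\mu=0$ to fix the normalisation. This gives
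$$|\langle H(\mu)\Theta,\Theta\rangle|\ll\sum_{\nu\equiv\mu\ (N)}e^{-|\nu|^2/N}.\tag6$$

Suppose that a unitary operator $U$ satisfies $UH(\mu)U^{-1}\in\mathbb CH(t\mu)$ for all μ. Expand the projections onto Θ and $U\Theta$ in the basis $H(\mu)$. Parseval's identity and (6) give
$$|\langle U\Theta,\Theta\rangle|^2\ll\frac1N\sum_{\substack{\nu,\nu'\in\mathbb Z[i]\\ \nu'\equiv t\nu\ (N)}}e^{-(|\nu|^2+|\nu'|^2)/N}.\tag7$$
Taking the trace of conjugation by $U$ gives
$$|\operatorname{tr}U|^2\le\#\{\mu\bmod N:t\mu\equiv\mu\}.\tag8$$
The same bound holds on $V_q$. In particular, each eigenspace of $\mathcal F_q$ has dimension $q/4+O(1)$.

Let $E=\frac14\sum_{m=0}^3i^{\kappa m}\mathcal F^{-m}$ be the projection onto the $i^\kappa$-eigenspace of $\mathcal F$. Define the linear functional
$$\mathcal E(R)=\langle R\Theta,\Theta\rangle-\frac4N\operatorname{tr}(RE).$$

**Lemma 7.** *If $R$ is an orthogonal projection commuting with $\rho(T)$, then $\mathcal E(R)\ll N^\varepsilon(\operatorname{rank}R/N)^{1/2}$.*

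*Proof.* The trace term satisfies this bound trivially. Let $\mathcal D$ be the average over $t\in T$ of the projection onto $\rho(t)\Theta$. Then
$$\langle R\Theta,\Theta\rangle=\operatorname{tr}(R\mathcal D)\le(\operatorname{rank}R\cdot\operatorname{tr}\mathcal D^2)^{1/2},\qquad \operatorname{tr}\mathcal D^2=\int_T|\langle\rho(t)\Theta,\Theta\rangle|^2dt.$$
We bound the integral by (7).

Let $d$ be the largest divisor of $N$ that divides ν. Put $\nu=d\mu$ and $M=N/d$. The congruence in (7) forces $\nu'=d\mu'$ with $|\mu'|^2\equiv|\mu|^2\pmod M$. The admissible $t$, if there are any, form a coset of the stabiliser of μ modulo $M$.

If $t\mu\equiv\mu\pmod M$, then also $t\bar\mu\equiv\bar\mu$, because $t\bar t=1$. Hence $2(t-1)\equiv0\pmod M$. The image of $T_p$ modulo $p^j$ has $\gg p^j$ elements, so this stabiliser has measure $\ll N^\varepsilon/M$.

Let $r_2(m)$ count representations as a sum of two squares. Using $r_2(m)\ll(1+m)^\varepsilon$ and $N/d^2\le M$, we get
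$$\operatorname{tr}\mathcal D^2\ll\frac{N^\varepsilon}N\sum_{d\mid N}\frac dN\sum_{m\equiv m'\ (N/d)}r_2(m)r_2(m')e^{-(m+m')d^2/N}\ll\frac{N^{2\varepsilon}}N\sum_{d\mid N}\frac dN\Big(1+\frac N{d^2}\Big).$$
This is $O(N^{3\varepsilon-1})$. ∎

**Lemma 8.** *Let $R$ have level $D\le N^{1/8}$ and operator norm at most 1. Let $Z=\bigotimes_q\mathcal F_q^{m_q}$, with arbitrary $m_q\in\mathbb Z/4$. Then $\mathcal E(RZ)\ll D^2N^{-1/4}$.*

*Proof.* The operator $R$ is a combination of $D^2$ operators $H(\mu)$, with coefficients of modulus at most 1. For $m\in\mathbb Z/4$, let $N_m$ be the product of the $q$ with $m_q\ne m$. By (8),
$$|\operatorname{tr}(RZ\mathcal F^{-m})|\le2D^2N/N_m.\tag9$$

*Case 1: some $N_m\le N^{1/4}$.* Since $\mathcal E(RZ\mathcal F)=i^\kappa\mathcal E(RZ)$, we may assume $m=0$. Then $RZ$ has level at most $N^{3/8}$. By (6),
$$\langle RZ\Theta,\Theta\rangle=\frac1N\operatorname{tr}(RZ)+O\big(Ne^{-N^{1/4}/2}\big).$$
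The other three $N_m$ are at least $N^{3/4}$, so (9) completes this case.

*Case 2: all $N_m>N^{1/4}$.* By (9), it suffices to prove that $\langle H(\mu)Z\Theta,\Theta\rangle\ll N^{-1/4}$ for every μ. Apply (7), with $t\equiv i^{m_q}\pmod q$. The sum runs over a lattice in $\mathbb C^2$ of covolume $N^2$.

Suppose that a point of this lattice has $|\nu|,|\nu'|<N^{1/4}/2$. Then $\nu'^4\equiv\nu^4\pmod N$ forces $\nu'=i^m\nu$ for some $m$. Hence $N_m\mid2\nu$, and so $\nu=\nu'=0$. Thus the first successive minimum is $\gg N^{1/4}$.

The lattice is stable under multiplication by $i$, so its successive minima satisfy $\lambda_1=\lambda_2$ and $\lambda_3=\lambda_4$. Minkowski's second theorem gives $\lambda_3\gg\sqrt N$. The sum in (7) is therefore $\ll\prod_r(1+\sqrt N/\lambda_r)\ll\sqrt N$, as required. ∎

## 7. Proof of Theorem B

Suppose $\theta_\chi(i)=0$. Fix a large absolute constant $p_0$, and then fix $k_0\ge168$ with $2^{k_0-8}>p_0$. Implied constants may now depend on $p_0$ and $k_0$.

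To each $q=p^k$ we attach a set $\Sigma_p$ of squares and an orthogonal projection $\Pi_q$ commuting with $\rho_q(T_p)$.

| Type | Condition | $\Sigma_p$ | Range of $\Pi_q$ |
|---|---|---|---|
| I | $p>p_0$, $k=1$ | $\{1\}$ | $V_q$ |
| II | $p>p_0$, $2\le k\le30$ | as in Lemma 6 | $V_q$ |
| III | $p>p_0$, $k>30$ | as in Lemma 6 | $V[\Omega]$ of Lemma 6 |
| IV | $p\le p_0$, $k\ge k_0$ | as in Lemma 5 | $V[\Omega]$ of Lemma 5 |
| V | $p\le p_0$, $k<k_0$ | $\{1\}$ | $W(\chi_q)$ |

The levels of the $\Pi_q$ are $1,1,p,p^{13},q$ respectively. Their product is $\ll N^{1/30}$. Put $\Sigma_p=\{1\}$ for $p\nmid N$, and let $\Sigma=\prod\Sigma_p\subset\hat{\mathbb Z}^\times$.

**Step 1: a tensor product orthogonal to Θ.** Factor $\chi_q=\xi_q\psi_q$ as in §5, with $\psi_q=1$ if $q$ is prime or 4. For $s\in\Sigma$ we have $\chi_q^s=\xi_q^s\psi_q^{s_p}$. Here $\xi_q^s$ depends only on $s$ modulo $p-1$, and hence only on the components $s_l$ with $l<p$.

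Let $\Xi_q=\{\xi_q^s:s\in\Sigma\}$. If $l^a$ exactly divides $p-1$, then $\Sigma_l$ has at most $l^{a/20}$ residues modulo $l^a$. For types II and III, this holds because $|\Sigma_l|\le l^{1/20}$ once $p_0$ is large. For type IV, there is only one residue unless $a>k_0-8\ge160$, and there are never more than $l^8$.

Hence $|\Xi_q|\le p^{1/20}$. Moreover $\Xi_q=\{\xi_q\}$ when $p\le p_0$, by the choice of $k_0$. Define
$$\widetilde W_q=\bigcap_{\xi\in\Xi_q}\ \sum_{s_p\in\Sigma_p}W(\xi\psi_q^{s_p}).$$

We claim that $\bigotimes\widetilde W_q\perp\Theta$. We show, by descending induction on $x$, that
$$\bigotimes_{p<x}W(\chi_q^s)\otimes\bigotimes_{p\ge x}\widetilde W_q\ \perp\ \Theta\qquad\text{for all }s\in\Sigma.$$
For large $x$ this is Lemma 1. To pass a prime $p$, vary $s_p$ alone. This changes neither $\xi_q^s$ nor the factors at smaller primes. So the factor at $p$ may be replaced by its sum over $s_p$, which contains $\widetilde W_q$.

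**Step 2: choosing Fourier eigenvalues.** By primitivity, $\mathcal F_q\chi_q$ is a multiple of $\bar\chi_q$. Choose fourth roots of unity $\lambda_q$ such that:

- $\lambda_q^2=\chi_q(-1)$;
- $\mathcal F_q\chi_q=\lambda_q\chi_q$ whenever $\chi_q$ is real;
- $\prod\lambda_q=i^\kappa$.

If χ is real, the last condition is Gauss's evaluation of the quadratic Gauss sum. Otherwise it can be arranged by changing the sign of $\lambda_q$ at one non-real factor.

Let $E_q$ be the projection onto the $\lambda_q$-eigenspace of $\mathcal F_q$. Let $Y_q$ be the range of $\Pi_qE_q$, and put $W_q=Y_q\cap\widetilde W_q$. These spaces are $T_p$-stable. We claim that
$$\dim W_q\gg q,\qquad \dim(Y_q/W_q)\le Cq^{29/30},\tag{10}$$
with $C$ independent of $p_0$ and $k_0$.

For type I, the second bound follows from Lemma 2(1) and $|\Xi_q|\le p^{1/20}$. If $\chi_q$ is real, we use here that $W(\chi_q)\subset Y_q$ and $\dim Y_q=q/4+O(1)$.

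For types II and III, it follows in the same way from Lemma 6. In type II we also use that $V[\Omega]$ has codimension at most $2q/p\le2q^{29/30}$. In all three types, taking $p_0$ large gives $\dim Y_q\ge q/5$ and hence $\dim W_q\ge q/10$.

For types IV and V we have $W_q=Y_q$. In type IV, the cyclic group generated by $\mathcal F_q$ permutes the cells of $V[\Omega]$ freely, so $\dim Y_q=\frac14\dim V[\Omega]\gg q$. In type V, $q$ is bounded and $E_q\chi_q\ne0$; for non-real $\chi_q$ this holds because $\mathcal F_q\chi_q\perp\chi_q$. This proves (10).

**Step 3: the contradiction.** Let $P$ be the projection onto $\bigotimes W_q$. Then $P\Theta=0$ by Step 1, and $PE=P$ by Step 2. By (10),
$$|\mathcal E(P)|=\frac4N\prod_q\dim W_q\gg N^{-\varepsilon}.\tag{11}$$

Let $Q_q$ be the projection onto the orthogonal complement of $W_q$ in $Y_q$. Expanding $P=\bigotimes(\Pi_qE_q-Q_q)$ gives
$$P=\sum_{\substack{d\mid N\\(d,N/d)=1}}\pm R_d,\qquad R_d=\bigotimes_{q\mid d}Q_q\otimes\bigotimes_{q\nmid d}\Pi_qE_q.$$
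There are $O(N^\varepsilon)$ terms. Each $R_d$ is an orthogonal projection commuting with $\rho(T)$.

If $d>N^{1/30}$, then (10) gives
$$\operatorname{rank}R_d\ll N^{1+\varepsilon}d^{-1/30}\le N^{1-1/900+\varepsilon}.$$
By Lemma 7, $\mathcal E(R_d)\ll N^{-1/1800+2\varepsilon}$.

If $d\le N^{1/30}$, write $R_d=R'\cdot\bigotimes_qE_q$, where $R'=\bigotimes_{q\mid d}Q_q\otimes\bigotimes_{q\nmid d}\Pi_q$ has level $\ll N^{1/15}$. The operator $\bigotimes E_q$ is an average of unimodular multiples of operators $\bigotimes\mathcal F_q^{m_q}$. By Lemma 8, $\mathcal E(R_d)\ll N^{2/15-1/4}$.

Summing over $d$ gives $\mathcal E(P)\ll N^{-1/1800+3\varepsilon}$. With $\varepsilon=10^{-4}$, this contradicts (11) once $N$ exceeds an effectively computable constant. ∎
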